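\documentclass[reqno]{article}
\usepackage[top=2.5cm,bottom=2.5cm,left=3cm,right=3cm]{geometry}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem,parskip,titlesec}
\usepackage{hyperref}
\titleformat{\section}[block]{\large\bfseries\filcenter}{\thesection.}{0.5em}{}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\newtheorem*{lproblem}{Problem}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VN}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\sG}{\mathrm{G}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\1}{\mathbf{1}}
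\newcommand{\eps}{\varepsilon}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\Id}{\mathrm{id}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Row}{Row}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ori}{or}
\renewcommand{\Re}{\operatorname{Re}}

\title{Cotlar identities on random trees\\ and the Hilbert transform of $\PSL_2(\RR)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $g\mapsto\sgn(g\cdot\infty)$ is a completely bounded Fourier multiplier on the noncommutative $L_p$-spaces of $\PSL_2(\RR)$ for $1<p<\infty$. The same holds, with a uniform constant, on every subgroup equipped with the discrete topology. This gives Hilbert transforms on all Fuchsian groups and on higher rank lattices such as $\PSL_2(\ZZ[\sqrt2])$. It also leads to a classification of the semialgebraic completely bounded idempotent $L_p$-multipliers of $\PSL_2(\RR)$. The proof combines a random Farey tessellation with a square function inequality along arbitrary geodesics of a tree. In higher dimensions we find rigidity instead. For a lattice in $\PSL_2(\CC)$, or in $\SO_0(n,1)$ with $n\geq3$, the multiplier of a half-space is completely bounded on $L_p$, $p\neq2$, if and only if its boundary covers a hypersurface of finite volume.
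\end{abstract}

\section*{Introduction}

Up to a constant, the classical Hilbert transform is the Fourier multiplier with symbol $\sgn(\xi)$. By a theorem of M.~Riesz it is bounded on $L_p(\RR)$ for $1<p<\infty$. Cotlar \cite{Cot} gave an algebraic proof, in which a quadratic identity turns a bound on $L_p$ into a bound on $L_{2p}$. The shape of the cut is essential: Fefferman \cite{Fef} showed that, in dimension at least two, a ball is a multiplier only for $p=2$. This article is about the half-spaces of hyperbolic geometry, for which the frequencies form a nonabelian group.

\textbf{Noncommutative Hilbert transforms.}
Let $\sG$ be a unimodular locally compact group with left regular representation $\lambda$. Its von Neumann algebra $\VN\sG$ carries the Plancherel trace, and hence spaces $L_p(\VN\sG)$. A bounded symbol $m:\sG\to\CC$ defines the Fourier multiplier
\[
  T_m:\int_\sG\widehat f(g)\,\lambda_g\,dg\;\longmapsto\;\int_\sG m(g)\,\widehat f(g)\,\lambda_g\,dg .
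\]
Its completely bounded norm on $L_p$ is the supremum of the norms of $\Id\otimes T_m$ on $L_p(M_n\otimes\VN\sG)$.

Mei and Ricard \cite{MR} brought Cotlar's method to free groups and free products. Gonz\'alez-P\'erez, Parcet and Xia \cite{GPX} reduced it to the equation $(m(gh)-m(g))(m(g^{-1})-m(h))=0$ and obtained solutions from actions on trees, on the line and on other tree-like spaces. Further developments can be found in \cite{LX,Mei}. When $m$ is the sign of a half-space, the equation essentially says that the translates of that half-space do not cross each other.

A motivating example in \cite{GPX} comes from the upper half plane. For $g=\pm[g_{kl}]\in\PSL_2(\RR)$, put
\[
  m_\HH(g)=\sgn\Re(g\cdot\ii)=\sgn(g_{11}g_{21}+g_{12}g_{22}).
\]
There is an analogous symbol on $\PSL_2(\CC)$. It was shown in \cite{GPX} that they restrict to $L_p$-multipliers of $\PSL_2(\ZZ)$ and $\PSL_2(\ZZ[\ii])$ respectively, and it was asked what happens on the ambient groups and on their other lattices.

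On the ambient groups, Parcet, de la Salle and Tablate \cite{PST} found a local obstruction of Fefferman type. For $p\neq2$, a completely bounded idempotent multiplier can jump across a smooth hypersurface only if that hypersurface is locally a coset of a subgroup. Among simple Lie groups, this leaves only those locally isomorphic to $\PSL_2(\RR)$. The universal cover acts on the line, so it has a Hilbert transform by \cite{GPX}. For $\PSL_2(\RR)$ itself, the natural candidate is obtained by moving the base point $\ii$ to the boundary:
\begin{equation}\label{eq:HT}\tag{HT}
  m_\partial(g)=\sgn(g\cdot\infty)=\sgn(g_{11}g_{21}).
\end{equation}
Here $\sgn(0)=\sgn(\infty)=0$. Neither of the usual methods applies to this symbol. Arcs of a circle do cross, so Cotlar's equation fails. The associated Herz--Schur multiplier is essentially a product of two triangular truncations, but Fourier--Schur transference is false for $\PSL_2(\RR)$ \cite{GPPW}. The closest global result we know is due to Wang, Xia and Yao \cite{WXY}, who obtain a continuous substitute for the Hilbert transform by induction from the modular group. Our main result treats the sharp symbol.

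\begin{ltheorem}\label{thm:A}
For every $1<p<\infty$ there is a constant $C_p$ such that
\[
  \big\|T_{m_\partial}:L_p(\VN\sG)\to L_p(\VN\sG)\big\|_\cb\leq C_p
\]
whenever $\sG$ is either the Lie group $\PSL_2(\RR)$ or any of its subgroups equipped with the discrete topology.
\end{ltheorem}

The subgroup is allowed to be dense. For instance, $\PSL_2(\ZZ[\sqrt2])$ is an irreducible lattice in $\PSL_2(\RR)\times\PSL_2(\RR)$. All its finite index subgroups have Serre's property (FA) \cite{Mar}, and none of them is left-orderable \cite{LM}. Its Hilbert transform is therefore of a kind sought in \cite[Section 4]{GPX}, as it comes neither from a free product nor from a left order.

\textbf{Random trees.}
Let $X$ be the trivalent tree, with a cyclic order on the three edges at each vertex. Three distinct ends $a,b,z\in\partial X$ span a tripod, and the cyclic order at its center gives a sign $\ori(a,b,z)=\pm1$. We put $\ori(a,b,z)=0$ if two of the ends coincide. Thus $\ori(a,b,z)$ records on which side of the geodesic $(a,b)$ the end $z$ lies. Write $\mathrm{Aut}_+(X)$ for the group of automorphisms preserving the cyclic orders.

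\begin{ltheorem}\label{thm:B}
Let a countable group $\Lambda$ act on a standard probability space $(\Omega,\PP)$ preserving the measure, and let $\sigma:\Lambda\times\Omega\to\mathrm{Aut}_+(X)$ be a measurable cocycle. Let $a,b,z:\Omega\to\partial X$ be measurable, with $a\neq b$ almost surely. Then
\[
  m(g)=\int_\Omega\ori\big(a(g\omega),\,b(g\omega),\,\sigma(g,\omega)z(\omega)\big)\,d\PP(\omega)
\]
satisfies $\|T_m:L_p(\VN\Lambda)\to L_p(\VN\Lambda)\|_\cb\leq C_p$ for $1<p<\infty$.
\end{ltheorem}

The multipliers of \cite{MR,GPX} cut a tree at a point. Here we cut along an entire geodesic, which may cross its translates in an arbitrary way. To handle the crossings, we decompose according to the vertex at which $z$ leaves the geodesic and prove a two-sided square function inequality, Theorem \ref{thm:LP}. The key is a five-term identity for two overlapping geodesics. It replaces Cotlar's identity in an induction from $p$ to $2p$, organized as in Pisier and Xu's proof of the Burkholder--Gundy inequalities \cite{PX}.

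Although $\PSL_2(\RR)$ preserves no Farey tessellation, it does preserve a probability measure on the space $\PSL_2(\RR)/\PSL_2(\ZZ)$ of all of them. Averaging over this space is Haagerup's induction \cite{Haa}, and in \cite{WXY} it smooths out the symbol. However, the orientation of three boundary points is the same in every tessellation. Since Theorem \ref{thm:B} allows arbitrary geodesics, the jump in \eqref{eq:HT} survives the average. This is reminiscent of Petermichl's use of random dyadic grids \cite{Pet}.

\textbf{Idempotent multipliers.}
Theorem \ref{thm:A} supplies a global converse to the local obstruction of \cite{PST}. Together they give a classification in the spirit of Cohen's idempotent theorem.

\begin{ltheorem}\label{thm:C}
Let $1<p\neq2<\infty$ and let $E\subseteq\PSL_2(\RR)$ be semialgebraic. The following are equivalent.
\begin{enumerate}[label={\rm\textbf{(\roman*)}}]
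\item $\1_E$ is a completely bounded multiplier on $L_p(\VN\,\PSL_2(\RR))$.
\item Up to a null set, $E$ is a finite Boolean combination of sets $\{g:g\cdot\xi\in U\}$ and $\{g:g^{-1}\cdot\xi\in U\}$, where $\xi\in\partial\HH^2$ and $U\subseteq\partial\HH^2$ is an arc.
\end{enumerate}
\end{ltheorem}

\textbf{Hyperbolic lattices and open questions.}
We now turn to the question on lattices. Let $P\subseteq\HH^n$ be a totally geodesic hyperplane and let $x_0\in\HH^n$. For $g\in\SO_0(n,1)$, put $m_P(g)=\pm1$ according to the side of $P$ containing $g\cdot x_0$, and $m_P(g)=0$ if $g\cdot x_0\in P$. For $n=3$ this includes the symbol on $\PSL_2(\CC)$ considered in \cite{GPX}. P\'erez Garc\'ia \cite{PG} proved its boundedness on $\PSL_2(\ZZ[\sqrt{-d}])$. For general lattices the answer is as follows.

\begin{ltheorem}\label{thm:D}
Let $n\geq3$, let $\Gamma\subseteq\SO_0(n,1)$ be a lattice and let $1<p\neq2<\infty$. The following are equivalent.
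\begin{enumerate}[label={\rm\textbf{(\roman*)}}]
\item $m_P|_\Gamma$ is a completely bounded multiplier on $L_p(\VN\Gamma)$.
\item The stabilizer of $P$ in $\Gamma$ acts on $P$ with finite covolume.
\end{enumerate}
If $\Gamma$ is not cocompact, they are also equivalent to the boundedness of the multiplier on $L_p(\VN\Gamma)$.
\end{ltheorem}

A lattice of $\SO_0(n,1)$, $n\geq3$, whose quotient contains infinitely many totally geodesic hypersurfaces of finite volume is arithmetic \cite{BFMS,MM}. Hence \emph{a lattice with completely bounded Hilbert transforms along infinitely many orbits of hyperplanes is arithmetic}.

In dimension two, Theorem \ref{thm:A} shows that the jump is the only obstruction for $m_\HH$. After smoothing on an arbitrarily thin neighborhood of the imaginary axis, $m_\HH$ becomes a multiplier on $\PSL_2(\RR)$ and on all its subgroups, see Corollary \ref{cor:smooth}. In particular, $m_\HH|_\Gamma$ is a multiplier unless $0$ is an accumulation point of the set of distances from $\Gamma\cdot\ii$ to the axis. We do not settle the remaining case.

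\begin{lproblem}\normalfont
Is $m_\HH|_\Gamma$ an $L_p$-multiplier for every lattice $\Gamma\subseteq\PSL_2(\RR)$? Can complete boundedness be replaced by boundedness in Theorem \ref{thm:D} when $\Gamma$ is cocompact?
\end{lproblem}

\section{Invariant matrices and random trees}\label{S1}

\textbf{Invariant matrices.}
Let a countable group $\Lambda$ act on a standard probability space $(\Omega,\PP)$ preserving the measure. We discard invariant null sets without mention. An \emph{index set} is a free $\Lambda$-set with finitely many orbits. Given index sets $I$ and $J$, an \emph{invariant matrix} on $I\times J$ is a family $A_{ij}\in L_\infty(\Omega)$ which vanishes outside finitely many orbits of $I\times J$ and satisfies
\[
  A_{gi,gj}(g\omega)=A_{ij}(\omega),\qquad g\in\Lambda .
\]
The rows and columns of such a matrix have boundedly many nonzero entries, so products and adjoints are again invariant matrices.

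The invariant matrices on $I\times I$ are weak-$\ast$ dense in the von Neumann algebra $\M_I$ of invariant elements of $L_\infty(\Omega;\mathcal B(\ell_2I))$. This is a matrix algebra over $L_\infty(\Omega)\rtimes\Lambda$, with finite trace
\[
  \tau(A)=\sum_{i\in\Lambda\backslash I}\int_\Omega A_{ii}\,d\PP .
\]
We regard a matrix on $I\times J$ as lying in a corner of $\M_{I\sqcup J}$ and put $\|A\|_p=\tau(|A|^p)^{1/p}$. H\"older's inequality, duality and interpolation then apply as usual. For even $p$, the quantity $\|A\|_p^p$ is the integral of a polynomial in finitely many entries and their conjugates. It is therefore continuous under bounded almost sure convergence of entries supported on a fixed finite set of orbits. All limits of invariant matrices below are of this kind.

The link with Fourier multipliers is the following. Let $I=\Lambda\times\{1,\dots,n\}$. For a finite sum $f=\sum_g\widehat f(g)\otimes\lambda_g\in M_n\otimes\VN\Lambda$, set
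\begin{equation}\label{eq:fourier}
  A^f_{(g,k),(h,l)}=\widehat f(g^{-1}h)_{kl}.
\end{equation}
The map $f\mapsto A^f$ is a trace-preserving $\ast$-homomorphism, so $\|A^f\|_p=\|f\|_p$. It turns $T_m$ into entrywise multiplication by $m(g^{-1}h)$.

\textbf{Random trees and random signs.}
Let $X$ be a countable tree with vertex set $V$, and put $\overline X=V\sqcup\partial X$. Let $\sigma:\Lambda\times\Omega\to\mathrm{Aut}(X)$ be a measurable cocycle, that is, $\sigma(gh,\omega)=\sigma(g,h\omega)\sigma(h,\omega)$. A \emph{field} of points on $I$ is a family of measurable maps $z_i:\Omega\to\overline X$ such that
\[
  z_{gi}(g\omega)=\sigma(g,\omega)\,z_i(\omega).
\]
Fields of edges or of subtrees are defined in the same way. Since $I$ is free, any measurable choice on orbit representatives extends uniquely to a field. We usually omit $\omega$ from the notation.

We will often enlarge $\Omega$ to $\Omega\times\{\pm1\}^V$, with the product measure and the measure-preserving action
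\[
  g(\omega,\eps)=\big(g\omega,\ \eps\circ\sigma(g,\omega)^{-1}\big).
\]
This does not change the norms of the original matrices. Integration in $\eps$, denoted by $\EE$, is a trace-preserving conditional expectation, and so it is contractive on every $L_p$. In the same way we may attach independent signs to oriented edges, or use Gaussian variables. All our constants are uniform in $\Lambda$, $\Omega$, $\sigma$, the index sets and the fields. An estimate that has been proved can thus be applied on any enlarged space.

We need a form of the noncommutative Khintchine inequality. For Gaussian crossed products it is due to Junge, Mei and Parcet \cite{JMP}. We include the standard proof by Gaussian integration by parts, see \cite{Tro}, which works for random trees as well.

\begin{lemma}\label{lem:khin}
Let $A$ be an invariant matrix on $I\times J$, and let $v_{ij}$ be random vertices, defined where $A_{ij}\neq0$, with $v_{gi,gj}(g\omega)=\sigma(g,\omega)v_{ij}(\omega)$. Put $A^\eps_{ij}=\eps(v_{ij})A_{ij}$. For every integer $p\geq2$,
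\[
  \|A^\eps\|_{2p}^2\leq4p\,\max\Big\{\big\|\EE[A^\eps(A^\eps)^\ast]\big\|_p,\ \big\|\EE[(A^\eps)^\ast A^\eps]\big\|_p\Big\}.
\]
\end{lemma}

\begin{proof}
Replace the signs by independent standard Gaussians $\gamma(v)$. This does not change the right-hand side, and conditioning on the signs of the Gaussians gives $\|A^\eps\|_{2p}^2\leq\frac\pi2\|A^\gamma\|_{2p}^2$. Let
\[
  Y=\begin{pmatrix}0&A^\gamma\\(A^\gamma)^\ast&0\end{pmatrix},
\]
and let $Y_1$ be the same matrix built from an independent Gaussian family. Both are self-adjoint and belong to every $L_q$ with $q<\infty$. Put $d=2p-2$. Expanding the trace into entries and applying Wick's formula for fixed $\omega$, we get
\[
  \tau(Y^{2p})=\sum_{k=0}^{d}\tau\big(Y_1Y^kY_1Y^{d-k}\big).
\]
Let $\mu$ be the joint spectral measure of left and right multiplication by $Y$ at the vector $Y_1\in L_2$. The $k$-th term equals $\int s^kt^{d-k}\,d\mu(s,t)$. Moreover, $\int s^d\,d\mu=\int t^d\,d\mu=\tau(Y_1^2Y^d)$. By H\"older's inequality and independence, each term is therefore at most
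\[
  \tau(Y_1^2Y^d)=\tau\big(\EE[Y^2]\,Y^d\big)\leq\|\EE[Y^2]\|_p\,\|Y\|_{2p}^d .
\]
Hence $\|Y\|_{2p}^2\leq(2p-1)\|\EE[Y^2]\|_p$. Finally, $\|Y\|_{2p}^2=2^{1/p}\|A^\gamma\|_{2p}^2$, while $\|\EE[Y^2]\|_p$ is at most $2^{1/p}$ times the maximum in the statement.
\end{proof}

\section{Cotlar identities along geodesics}\label{S2}

\textbf{Disjoint half-trees.}
Removing an edge splits $\overline X$ into two \emph{half-trees}. Let $\hh_{i,\alpha}$ be a field of half-trees on $I\times\{1,\dots,N\}$. We assume that for each $i$ the sets $\hh_{i,1},\dots,\hh_{i,N}$ are pairwise disjoint, and that there is a field of points $w_i$ lying in none of them. Both conditions are automatic if $N=1$. Given a field of points $z$ on $J$ and an invariant matrix $A$ on $I\times J$, define
\[
  R_z(A)_{(i,\alpha),j}=\1[z_j\in\hh_{i,\alpha}]\,A_{ij}.
\]
Thus $R_z$ splits each row of $A$ into disjointly supported rows. For $N=1$, the next estimate is a matrix version of the boundedness of the Hilbert transforms on trees in \cite{MR,GPX}, and the proof starts from their identity.

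\begin{proposition}\label{prp:split}
If $p=2^k$ with $k\geq1$, then $\|R_z(A)\|_p\leq p^2\|A\|_p$.
\end{proposition}

\begin{proof}
Let $r_p$ be the best constant over all data. Disjointness gives $r_2\leq1$, so it suffices to show that $r_{2p}\leq4r_p$.

Let $\hh,\hh'$ be half-trees with indicator functions $\chi,\chi'$. Write $(u,v)$ and $(u',v')$ for their boundary edges, where $v\in\hh$ and $v'\in\hh'$. Put $\delta=\1[\hh=\hh']$. Then
\begin{equation}\label{eq:cotlar0}
  \big(\chi(z)-\chi(u')\big)\big(\chi'(z)-\chi'(u)\big)=\delta\,\chi'(z),\qquad z\in\overline X .
\end{equation}
This is immediate when $\hh'$ is $\hh$ or its complement. Otherwise the two edges are distinct, and they cannot each separate $z$ from the other one, so one of the factors vanishes.

Evaluating \eqref{eq:cotlar0} at a point $w'\notin\hh'$ gives $\chi(u')\chi'(u)=\chi(w')\chi'(u)$. Since also $\delta=\delta\chi(v')$, we obtain
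\[
  \chi(z)\chi'(z)=\chi(u')\chi'(z)+\chi'(u)\chi(z)+\delta\,\chi(v')\chi'(z)-\chi(w')\chi'(u).
\]
We apply this to $\hh=\hh_{i,\alpha}$, $\hh'=\hh_{i',\alpha'}$, $w'=w_{i'}$ and $z=z_j$, multiply by $A_{ij}\overline{A_{i'j}}$ and sum in $j$. The vertices $u$ and $v$ form fields on $I\times\{1,\dots,N\}$. With $Z=A\,R_z(A)^\ast$, the result reads
\[
  R_z(A)R_z(A)^\ast=R_u(Z)+R_u(Z)^\ast+\Delta\big(R_v(Z)\big)-R_u\big(R_w(AA^\ast)^\ast\big)^\ast ,
\]
where $\Delta$ is entrywise multiplication by $\delta$. The map $\Delta$ is contractive on $L_p$. Indeed, $\Delta(Y)=\EE[UYU]$, where we attach independent signs to oriented edges and $U$ is the diagonal matrix with entries $\eps(u_{i,\alpha},v_{i,\alpha})$.

Assume $\|A\|_{2p}=1$. The finite number $t=\|R_z(A)\|_{2p}$ satisfies $\|Z\|_p\leq t$, and hence $t^2\leq3r_pt+r_p^2$. It follows that $t\leq4r_p$.
\end{proof}

\textbf{The square function of a geodesic.}
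For the rest of this section $X$ is the trivalent tree. Fix fields of ends $a_i\neq b_i$ on $I$ and let $\ell_i$ be the geodesic joining them. For an end $z\notin\{a_i,b_i\}$, let $\pr_i(z)\in V$ be the vertex at which $z$ branches off $\ell_i$. For $z\in\{a_i,b_i\}$, put $\pr_i(z)=z$.

Given a field of ends $z$ on $J$, we write $v_{ij}=\pr_i(z_j)$. An invariant matrix $A$ on $I\times J$ is \emph{nondegenerate} if $A_{ij}=0$ whenever $z_j\in\{a_i,b_i\}$. For any $A$, let $A^\circ$ be the nondegenerate matrix obtained by deleting those entries. The symbol $\1[z_j=a_i]$ is the limit of $\1[z_j\in\hh_i]$ along fields of half-trees shrinking to $a_i$, and similarly for $b_i$. Proposition \ref{prp:split} with $N=1$ therefore gives
\begin{equation}\label{eq:nondeg}
  \|A^\circ\|_p\leq(1+2p^2)\|A\|_p,\qquad p=2^k,\ k\geq1 .
\end{equation}
For nondegenerate $A$, define invariant matrices on $I\times I$ and $J\times J$ by
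\[
  \Row(A)_{ii'}=\sum_j\1[v_{ij}=v_{i'j}]\,A_{ij}\overline{A_{i'j}},
  \qquad
  \Col(A)_{jj'}=\sum_i\1[v_{ij}=v_{ij'}]\,\overline{A_{ij}}A_{ij'} .
\]
If $A_v$ denotes the part of $A$ on which $v_{ij}=v$, then for each $\omega$
\begin{equation}\label{eq:squares}
  \Row(A)=\sum_{v\in V}A_vA_v^\ast,\qquad\Col(A)=\sum_{v\in V}A_v^\ast A_v .
\end{equation}
The individual pieces $A_v$ need not be invariant, but these two sums are. We put
\[
  \|A\|_{\rc,2p}=\max\big\{\|\Row(A)\|_p,\ \|\Col(A)\|_p\big\}^{1/2}.
\]

\begin{theorem}\label{thm:LP}
Let $q=2^k$ with $k\geq2$. There is a constant $K_q$ such that every nondegenerate $A$ satisfies
\[
  K_q^{-1}\|A\|_q\leq\|A\|_{\rc,q}\leq K_q\|A\|_q .
\]
\end{theorem}

The geometric input is the following substitute for Cotlar's identity.

\begin{lemma}\label{lem:five}
Let $\ell=(a,b)$ and $\ell'=(a',b')$ be geodesics of $X$ with projections $\pr$ and $\pr'$, and let $z\in\partial X\setminus\{a,b,a',b'\}$.
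\begin{enumerate}[label={\rm\textbf{(\roman*)}}]
\item $\ell$ and $\ell'$ are disjoint if and only if $\pr(a')$ and $\pr(b')$ are the same vertex.
\item If they meet, then exactly one of the following five equalities holds:
\[
  \pr(z)=\pr'(z),\quad \pr(z)=\pr(a'),\quad \pr(z)=\pr(b'),\quad \pr'(z)=\pr'(a),\quad \pr'(z)=\pr'(b).
\]
\item If they are disjoint, then $\pr(z)=\pr(a')$ or $\pr'(z)=\pr'(a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that the geodesics are disjoint. Then $\ell'$ lies in a single half-tree $\hh$ branching off $\ell$, so $\pr(a')=\pr(b')$ is a vertex. If $\pr(z)\neq\pr(a')$, then $z$ and $a$ both lie in the complement of $\hh$. That complement is connected and disjoint from $\ell'$, so $\pr'(z)=\pr'(a)$.

Suppose now that they meet. Since $X$ is trivalent, $S=\ell\cap\ell'$ contains an edge. So $S$ has two distinct extremities, each of which is a vertex or an end. They are $\pr(a')$ and $\pr(b')$, and also $\pr'(a)$ and $\pr'(b)$ in some order. This completes the proof of (i).

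At a finite extremity of $S$ all three edges belong to $\ell\cup\ell'$. Hence the vertex $x$ at which $z$ branches off $\ell\cup\ell'$ is not an extremity. If $x$ is interior to $S$, then $\pr(z)=\pr'(z)=x$, and only the first equality holds. If $x\in\ell'\setminus\ell$, then $\pr'(z)=x\notin\ell$ while $\pr(z)$ is an extremity. In that case exactly one of the second and third equalities holds, and the other three fail. The case $x\in\ell\setminus\ell'$ is symmetric.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm:LP})]
A \emph{labelling} is a measurable function $\phi:\Omega\times V\to\CC$ with $|\phi|\leq1$ and $\phi(g\omega,\sigma(g,\omega)v)=\phi(\omega,v)$. We extend it by zero to $\partial X$ and put
\[
  M^z_\phi(A)_{ij}=\phi\big(\pr_i(z_j)\big)\,A_{ij}.
\]
Let $c_p$ be the supremum of the $L_p$-norms of these maps over all data. Clearly $c_2\leq1$.

The theorem for the exponent $q$ implies that $c_q<\infty$. Indeed, $M_\phi^z(A)=M^z_\phi(A^\circ)$, and \eqref{eq:squares} shows that $M^z_\phi$ does not increase $\Row$ or $\Col$ in the operator order. Together with \eqref{eq:nondeg}, this gives $c_q\leq K_q^2(1+2q^2)$. By induction, it remains to prove the theorem for $q=2p$ assuming that $c_p<\infty$.

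Fix a nondegenerate $A$ and set
\[
  s=\|A\|_{2p},\qquad t=\|A\|_{\rc,2p},\qquad\kappa=2\sqrt p\,c_p .
\]
Both $s$ and $t$ are finite.

\emph{Step 1: the column term.}
Enumerate the vertices of $\ell_i$ by fields $x_{i,\alpha}$, $\alpha\geq1$, and let $\hh_{i,\alpha}$ be the half-tree branching off $\ell_i$ at $x_{i,\alpha}$. These half-trees are disjoint and do not contain $w_i=a_i$. Moreover, $z_j\in\hh_{i,\alpha}$ if and only if $v_{ij}=x_{i,\alpha}$. If $R_z$ is defined from the first $N$ of them, then $R_z(A)^\ast R_z(A)\to\Col(A)$ as $N\to\infty$. By Proposition \ref{prp:split},
\begin{equation}\label{eq:col}
  \|\Col(A)\|_p\leq(2p)^4s^2 .
\end{equation}

\emph{Step 2: paraproducts.}
As in \cite{MR}, we detect coincidences by averaging over signs. New independent signs $\eps$ on $V$ form a labelling on the enlarged space, and Lemma \ref{lem:khin} gives $\|M^z_\eps(A)\|_{2p}\leq2\sqrt p\,t$.

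The fields $a$ and $b$ can also be used as column fields. This gives maps $M^a_\eps$ and $M^b_\eps$ on matrices indexed by $I\times I$, of norm at most $c_p$ on $L_p$. For $e\in\{a,b\}$, define
\begin{align*}
  (\Pi_e)_{ii'}&=\sum_j\1[v_{ij}=\pr_i(e_{i'})]\,A_{ij}\overline{A_{i'j}},\\
  Q_{ii'}&=\sum_j\1[v_{ij}=\pr_i(a_{i'})]\,\1[v_{i'j}=\pr_{i'}(a_i)]\,A_{ij}\overline{A_{i'j}} .
\end{align*}
Let $D$ be entrywise multiplication by $\1[\ell_i\cap\ell_{i'}=\emptyset]$. Let $\eps'$ be an independent copy of $\eps$. Orthogonality of the signs and Lemma \ref{lem:five}(i) give
\begin{align*}
  \Pi_e&=\EE\,M^e_\eps\big(M^z_\eps(A)\,A^\ast\big),\\
  Q&=\EE\,M^a_\eps\Big(M^a_{\eps'}\big(M^z_{\eps'}(A)\,M^z_\eps(A)^\ast\big)^\ast\Big),\\
  D(Y)&=\EE\,M^a_\eps\big(M^b_\eps(Y)\big).
\end{align*}
Consequently
\begin{equation}\label{eq:para}
  \|\Pi_e\|_p\leq\kappa\,st,\qquad\|Q\|_p\leq\kappa^2t^2,\qquad\|D:L_p\to L_p\|\leq c_p^2 .
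\end{equation}

\emph{Step 3: the Cotlar identities.}
Put $\Pi=\Pi_a+\Pi_b$. The entries of $\Row(A)$ vanish when $\ell_i$ and $\ell_{i'}$ are disjoint. Thus, parts (ii) and (iii) of Lemma \ref{lem:five} give, respectively,
\begin{align}
  (\Id-D)(AA^\ast)&=\Row(A)+(\Id-D)(\Pi+\Pi^\ast),\label{eq:C1}\\
  D(AA^\ast)&=D(\Pi_a+\Pi_a^\ast-Q).\label{eq:C2}
\end{align}
Solving \eqref{eq:C1} for $\Row(A)$ and using \eqref{eq:col} and \eqref{eq:para}, we obtain
\[
  t^2\leq(2p)^4s^2+(1+c_p^2)(s^2+4\kappa\,st).
\]
On the other hand, adding \eqref{eq:C1} and \eqref{eq:C2} yields
\[
  s^2\leq t^2+4(1+c_p^2)\,\kappa\,st+c_p^2\,(2\kappa\,st+\kappa^2t^2).
\]
The first quadratic inequality bounds $t$ by a multiple of $s$, and the second bounds $s$ by a multiple of $t$. The constants depend only on $p$.
\end{proof}

\textbf{Cutting along a geodesic.}
Assume now that $\sigma$ takes values in $\mathrm{Aut}_+(X)$. Then
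\[
  H(A)_{ij}=\ori(a_i,b_i,z_j)\,A_{ij}
\]
is again an invariant matrix.

\begin{theorem}\label{thm:planar}
For $1<p<\infty$ there is a constant $C_p$ such that $\|H(A)\|_p\leq C_p\|A\|_p$.
\end{theorem}

\begin{proof}
The map $H$ is a self-adjoint contraction on $L_2$. By interpolation and duality we may assume that $p=2^k\geq4$, and by \eqref{eq:nondeg} that $A$ is nondegenerate. Put $B=H(A)$. By Theorem \ref{thm:LP}, it is enough to bound $\|B\|_{\rc,p}$ by a multiple of $\|A\|_{\rc,p}$.

Only one edge leaves $\ell_i$ at each of its vertices. Hence $\ori(a_i,b_i,z_j)$ is determined by $i$ and $v_{ij}$, and so $\Col(B)=\Col(A)$.

For the row term, enumerate $V$ by fields $y_{j,\alpha}$ on $J$, $\alpha\geq1$. At $y_{j,\alpha}$, take the edge that follows in the cyclic order the edge pointing towards $z_j$, and let $\hh_{j,\alpha}$ be the half-tree beyond it. If $v_{ij}=y_{j,\alpha}$, then
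\[
  \ori(a_i,b_i,z_j)=2\cdot\1[a_i\in\hh_{j,\alpha}]-1 .
\]
Define an invariant matrix on $(J\times\{1,\dots,N\})\times I$ by
\[
  (A_N)_{(j,\alpha),i}=\1[v_{ij}=y_{j,\alpha}]\,\overline{A_{ij}},
\]
and define $B_N$ from $B$ in the same way. Proposition \ref{prp:split}, applied with the single half-tree $\hh_{j,\alpha}$ for each row $(j,\alpha)$, gives $\|B_N\|_p\leq(2p^2+1)\|A_N\|_p$. As $N\to\infty$ we have $A_N^\ast A_N\to\Row(A)$ and $B_N^\ast B_N\to\Row(B)$. Therefore $\|B\|_{\rc,p}\leq(2p^2+1)\|A\|_{\rc,p}$.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm:B})]
Let $I=J=\Lambda\times\{1,\dots,n\}$. Consider the fields whose values at each index $(1_\Lambda,k)$ are the given maps $a$, $b$ and $z$. Apply Theorem \ref{thm:planar} to the matrix $A^f$ of \eqref{eq:fourier}. Integration over $\Omega$ is a trace-preserving conditional expectation, and it sends $H(A^f)$ to $A^{T_mf}$.
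\end{proof}

\section{Multipliers on \texorpdfstring{$\PSL_2(\RR)$}{PSL2(R)}}\label{S3}

In this section $\sG=\PSL_2(\RR)$. We also write $\ori$ for the orientation of triples on the circle $\partial\HH^2=\RR\cup\{\infty\}$. It equals $1$ on increasing triples and $0$ on triples with a repeated point. It is $\sG$-invariant and $m_\partial(g)=\ori(\infty,0,g\cdot\infty)$, so that
\begin{equation}\label{eq:symbol}
  m_\partial(g^{-1}h)=\ori(g\cdot\infty,\ g\cdot0,\ h\cdot\infty).
\end{equation}

\textbf{The random Farey tree.}
The Farey tessellation consists of the $\PSL_2(\ZZ)$-translates of the ideal triangle with vertices $0,1,\infty$. Its dual graph $X$ is the trivalent tree. The orientation of the plane orders the edges at each vertex cyclically, and $\PSL_2(\ZZ)$ preserves these orders.

Every irrational $\xi$ determines an end $\iota(\xi)$, given by the triangles crossed by a ray converging to $\xi$. The map $\iota$ is Borel, injective and $\PSL_2(\ZZ)$-equivariant. It also preserves $\ori$. Indeed, three distinct irrationals lie beyond the three sides of a unique triangle, and that triangle is the center of their tripod.

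\begin{proposition}\label{prp:circle}
Let $\Lambda\subseteq\sG$ be a countable subgroup. Let $a,b:I\to\partial\HH^2$ and $z:J\to\partial\HH^2$ be equivariant maps on index sets, with $a_i\neq b_i$. For $1<p<\infty$ and every invariant matrix $A$ with constant entries,
\[
  \big\|\big[\ori(a_i,b_i,z_j)\,A_{ij}\big]_{i,j}\big\|_p\leq C_p\|A\|_p .
\]
\end{proposition}

\begin{proof}
Let $\Omega=\sG/\PSL_2(\ZZ)$ with its $\sG$-invariant probability measure. Choose a Borel section $s:\Omega\to\sG$ and put
\[
  \sigma(g,\omega)=s(g\omega)^{-1}g\,s(\omega)\in\PSL_2(\ZZ)\subseteq\mathrm{Aut}_+(X).
\]
For fixed $\xi\in\partial\HH^2$, the set $\{g\in\sG:g^{-1}\cdot\xi\in\QQ\cup\{\infty\}\}$ is Haar null and right $\PSL_2(\ZZ)$-invariant. Thus the ends
\[
  \iota\big(s(\omega)^{-1}a_i\big),\qquad\iota\big(s(\omega)^{-1}b_i\big),\qquad\iota\big(s(\omega)^{-1}z_j\big)
\]
are almost surely defined for all $i$ and $j$. They are fields for the cocycle $\sigma$. Their orientation equals $\ori(a_i,b_i,z_j)$ and does not depend on $\omega$. The claim now follows from Theorem \ref{thm:planar}.
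\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm:A})]
Consider first a subgroup with the discrete topology. Any finitely supported $f$ is supported on a countable subgroup $\Lambda$. The estimate then follows from \eqref{eq:fourier}, \eqref{eq:symbol} and Proposition \ref{prp:circle}.

For the Lie group, it suffices by interpolation and duality to treat even $p$. Let $\Lambda\subseteq\sG$ be a cocompact lattice and write $\sG=\bigsqcup_{\gamma\in\Lambda}\gamma F$, with $F$ Borel and relatively compact. Normalize the Haar measure so that $F$ has measure one. Let $\widehat f:\sG\to M_n$ be bounded, Borel and compactly supported. The corresponding elements $f$ are dense in $L_p(M_n\otimes\VN\sG)$, and they form a class preserved by $T_{m_\partial}$. With $x_{p+1}=x_1$, Plancherel's theorem gives
\begin{equation}\label{eq:moment}
  \|f\|_p^p=\int_{F\times\sG^{p-1}}\Tr\prod_{k=1}^{p/2}\widehat f(x_{2k-1}^{-1}x_{2k})\,\widehat f(x_{2k+1}^{-1}x_{2k})^\ast\;dx_1\cdots dx_p .
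\end{equation}
Choose $d_1,\dots,d_N\in F$ independently and uniformly. For each such choice, consider the invariant matrix on $\Lambda\times\{1,\dots,N\}\times\{1,\dots,n\}$ with $n\times n$ blocks
\[
  A_N(f)_{(\gamma,r),(\gamma',r')}=N^{-1}\,\widehat f\big((\gamma d_r)^{-1}\gamma'd_{r'}\big).
\]
It is supported on finitely many orbits because $\widehat f$ has compact support and $F$ is relatively compact. Expanding the trace, we find
\[
  \|A_N(f)\|_p^p=N^{-p}\sum_{r_1,\dots,r_p=1}^N\Psi(d_{r_1},\dots,d_{r_p}).
\]
Here $\Psi:F^p\to\CC$ is the bounded function obtained by summing the integrand of \eqref{eq:moment} over the $\Lambda$-translates of $x_2,\dots,x_p$. Each term with distinct indices has expectation $\int_{F^p}\Psi=\|f\|_p^p$, and there are $O(N^{p-1})$ other terms. So the expectation of $\|A_N(f)\|_p^p$ tends to $\|f\|_p^p$.

Attach to the index $(\gamma,r,k)$ the points $a=z=\gamma d_r\cdot\infty$ and $b=\gamma d_r\cdot0$. By \eqref{eq:symbol} and Proposition \ref{prp:circle},
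\[
  \|A_N(T_{m_\partial}f)\|_p^p\leq C_p^p\,\|A_N(f)\|_p^p .
\]
Taking expectations and letting $N\to\infty$ finishes the proof.
\end{proof}

\textbf{Smoothing the half plane.}
Fix $1<p<\infty$. Let $\mathfrak M_p$ be the algebra of bounded Borel symbols that are completely bounded $L_p$-multipliers both on $\sG$ and on $\sG$ with the discrete topology. We give it the larger of the two norms. This norm is invariant under left and right translations and under inversion, and it satisfies Minkowski's integral inequality.

Let $\xi\in\partial\HH^2$ and let $U$ be an open arc with distinct endpoints. The function $\1_U(g\cdot\xi)$ is a two-sided translate of $(m_\partial+m_\partial^2)/2$. By Theorem \ref{thm:A},
\begin{equation}\label{eq:arcs}
  \big\|g\mapsto\1_U(g^{\pm1}\cdot\xi)\big\|_{\mathfrak M_p}\lesssim_p1 .
\end{equation}
Let $\theta(g)=\arctan(g_{11}g_{21}+g_{12}g_{22})$. This is the signed Euclidean angle between $g\cdot\ii$ and the imaginary axis, and $m_\HH=\sgn\theta$.

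\begin{corollary}\label{cor:smooth}
If $\Phi\in C^\infty[-\frac\pi2,\frac\pi2]$, then $\Phi\circ\theta\in\mathfrak M_p$. In particular, $m_\HH|_\Gamma$ is a completely bounded multiplier on $L_p(\VN\Gamma)$ for every subgroup $\Gamma$ such that $0$ is not an accumulation point of $\theta(\Gamma)$.
\end{corollary}

\begin{proof}
The average of $m_\partial(gk)$ over $k\in\mathrm{PSO}(2)$ is the harmonic extension of $\sgn$ evaluated at $g\cdot\ii$, which is $2\theta(g)/\pi$. Hence all polynomials in $\theta$ belong to $\mathfrak M_p$. After subtracting a polynomial from $\Phi$, we may assume that it extends to a $\pi$-periodic function of class $C^4$.

A $C^1$ function $\psi$ on the circle is a constant plus an integral of indicators of arcs against $\psi'$. By \eqref{eq:arcs}, the symbol $\psi(g^{-1}\cdot\xi)$ has norm $\lesssim_p\|\psi\|_\infty+\|\psi'\|_1$.

Put $\rho_k=g_{k1}+\ii g_{k2}$ for $k=1,2$. Since $\overline{\rho_1}\rho_2=\tan\theta+\ii$, we have
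\[
  e^{2\ii\theta}=-(\rho_1/\overline{\rho_1})\,(\overline{\rho_2}/\rho_2).
\]
The two factors are smooth unimodular functions of $g^{-1}\cdot0$ and $g^{-1}\cdot\infty$ respectively. So $\|e^{2\ii k\theta}\|_{\mathfrak M_p}\lesssim_p1+k^2$ for $k\in\ZZ$. The Fourier coefficients of $\Phi$ are $O(k^{-4})$, which proves the first claim.

For the second one, take $\Phi$ odd and equal to $1$ on $[\eta,\frac\pi2]$, with $\eta>0$ small enough.
\end{proof}

\textbf{Semialgebraic idempotents.}
We call a subset of $\sG$ semialgebraic if its preimage in $\mathrm{SL}_2(\RR)$ is. We use the following consequence of \cite[Theorem B and Corollary B2]{PST}.

\emph{Let $p\neq2$ and let $\1_E$ be a completely bounded $L_p$-multiplier on $\sG$. Suppose that near a point $E$ agrees almost everywhere with one side of a smooth hypersurface. Then, near that point, the hypersurface is a coset of a subgroup of codimension one.}

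The two-dimensional connected subgroups of $\sG$ are the stabilizers of boundary points. Their cosets are the surfaces
\[
  \Sigma_{u,v}=\{g\in\sG:\langle gu,v\rangle=0\},\qquad u,v\in\RR^2\setminus\{0\}.
\]

\begin{proof}[Proof (of Theorem \ref{thm:C})]
That (ii) implies (i) follows from \eqref{eq:arcs}.

Assume (i). Stratify $\sG$ into finitely many connected analytic submanifolds, satisfying the frontier condition, so that $E$ is a union of strata \cite[Chapter 9]{BCR}. Suppose that at some point of a two-dimensional stratum exactly one of its two sides lies in $E$. By the result quoted above and analytic continuation, that stratum is contained in one surface $\Sigma_{u,v}$. The strata of dimension at most one do not disconnect any connected open set. Hence there are finite sets $\mathcal U,\mathcal V\subseteq\RR^2\setminus\{0\}$ such that $\1_E$ is almost everywhere constant on each component of
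\[
  \sG\setminus\bigcup_{u\in\mathcal U,\,v\in\mathcal V}\Sigma_{u,v}.
\]
We may assume that both $\mathcal U$ and $\mathcal V$ span $\RR^2$.

For a sign pattern $s:\mathcal U\times\mathcal V\to\{\pm1\}$, consider the open convex cone
\[
  C_s=\big\{g\in M_2(\RR):\sgn\langle gu,v\rangle=s(u,v)\text{ for all }u\in\mathcal U,\ v\in\mathcal V\big\}.
\]
Let $\sG_s$ be the image of $C_s\cap\{\det>0\}$ in $\sG$. It is described by prescribing the signs of the products $\langle gu,v\rangle\langle gu,v'\rangle$ and $\langle gu,v\rangle\langle gu',v\rangle$. Up to null sets, each such condition is trivial or has the form $g^{\pm1}\cdot\xi\in U$. It therefore suffices to prove that every nonempty $\sG_s$ is connected, for then $E$ is a union of such sets up to a null set.

We use the identity
\[
  \langle gu,v\rangle\langle gu',v'\rangle-\langle gu,v'\rangle\langle gu',v\rangle=\det(g)\det(u,u')\det(v,v').
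\]
If $s(u,v)s(u',v')\neq s(u,v')s(u',v)$ for some choice of vectors, it shows that $\det$ has constant sign on $C_s$. In that case $\sG_s$ is the image of a convex set.

Otherwise $s(u,v)=s_1(u)s_2(v)$, and after changing the signs of some vectors we may assume that $s\equiv1$. Since $C_s$ is nonempty, each of $\mathcal U$ and $\mathcal V$ then lies in an open half plane. Let $u_1,u_2$ and $v_1,v_2$ generate the extreme rays of the cones that they span. In the coordinates $x_{kl}=\langle gu_k,v_l\rangle$, the cone $C_s$ is the positive orthant. The condition $\det g>0$ is a strict inequality between $x_{11}x_{22}$ and $x_{12}x_{21}$, which defines a half-space in the variables $\log x_{kl}$. So $\sG_s$ is connected in this case too.
\end{proof}

\section{Hilbert transforms over hyperbolic lattices}\label{S4}

Let $n\geq3$ and let $\Gamma\subseteq\SO_0(n,1)$ be a lattice. In the hyperboloid model, $P$ is the orthogonal complement of a unit spacelike vector $\nu$ for the Lorentz form, and $m_P(g)=\sgn\langle gx_0,\nu\rangle$.

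The stabilizer $\SO_0(n-1,1)$ of $\nu$ is a maximal connected subgroup and, because $n\geq3$, it is generated by unipotent elements. The orbit closure theorem of Ratner \cite{Rat}, see also Shah \cite{Sha}, thus gives the following dichotomy.
\begin{itemize}
\item If the stabilizer of $P$ in $\Gamma$ acts on $P$ with finite covolume, then the family of hyperplanes $\Gamma P$ is locally finite.
\item Otherwise, $\Gamma\nu$ is dense in the set of unit spacelike vectors.
\end{itemize}

In the first case we remove the crossings by passing to a congruence subgroup, an idea that goes back to Millson \cite{Mil} and Long \cite{Lon}.

\begin{lemma}\label{lem:disjoint}
If $\Gamma P$ is locally finite, there is a finite index subgroup $\Gamma_0\subseteq\Gamma$ such that any two hyperplanes of $\Gamma_0P$ are equal or disjoint.
\end{lemma}

\begin{proof}
There is a compact set $K\subseteq\HH^n$ such that the complement of $\Gamma K$ is contained in a disjoint union of open horoballs. No horoball contains a complete geodesic, so every complete geodesic meets $\Gamma K$.

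The hyperplanes $P$ and $\gamma P$ cross if and only if $|\langle\gamma\nu,\nu\rangle|<1$. Their intersection then contains a complete geodesic, so some translate of the pair consists of two hyperplanes meeting $K$. By local finiteness, the set $S$ of values of $\langle\gamma\nu,\nu\rangle$ in $(-1,1)$ is finite.

Since $\Gamma$ is finitely generated, there is a finitely generated ring $R\subseteq\RR$ containing its matrix entries, the coordinates of $\nu$ and the numbers $(1-t)^{-1}$ for $t\in S$. The quotient of $R$ by a maximal ideal is a finite field. Let $\Gamma_0$ be the kernel of reduction modulo that ideal. For $\gamma\in\Gamma_0$, the number $1-\langle\gamma\nu,\nu\rangle$ lies in the ideal and so is not invertible in $R$. Hence $\langle\gamma\nu,\nu\rangle\notin S$.
\end{proof}

In the dense case we use Fefferman's theorem \cite{Fef} in its periodic form, obtained by classical transference \cite[Section 4.3]{Gra}. \emph{If $Z\subseteq\RR^d$ is a lattice, $d\geq2$ and $p\neq2$, then the symbols}
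\begin{equation}\label{eq:ball}
  \beta_r(k)=\sgn(r-|k|),\qquad k\in Z,
\end{equation}
\emph{are not uniformly bounded multipliers on $L_p(\VN Z)$.} Here $r$ ranges over the positive numbers that are not the length of a vector of $Z$.

\begin{proof}[Proof (of Theorem \ref{thm:D})]
Assume (ii) and take $\Gamma_0$ from Lemma \ref{lem:disjoint}. Let $X$ be the tree whose edges are the hyperplanes of $\Gamma_0P$ and whose vertices are the complementary regions. The group $\Gamma_0$ acts on $X$, and the positive side of $P$ defines a half-tree $\hh$.

If $x\in\HH^n$ lies in the region $v$, then
\[
  \sgn\langle\gamma x,\nu\rangle=2\cdot\1[\gamma v\in\hh]-1,\qquad\gamma\in\Gamma_0 .
\]
If $x$ lies on one of the hyperplanes, the left-hand side is the average of the expressions for the two adjacent regions. In both cases it is a completely bounded multiplier on $L_p(\VN\Gamma_0)$. This follows from \eqref{eq:fourier} and Proposition \ref{prp:split}, with $N=1$ and $\Omega$ a point, by interpolation and duality.

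Now write $\Gamma=\bigsqcup_k\Gamma_0\gamma_k$, and accordingly $f=\sum_kf_k\lambda_{\gamma_k}$ with each $f_k$ supported on $\Gamma_0$. By conditional expectation, $\|f_k\|_p\leq\|f\|_p$. The multiplier $T_{m_P}$ acts on $f_k$ through the symbol above with $x=\gamma_kx_0$. The sum is finite, so (i) follows.

Assume that (ii) fails, so that $\Gamma\nu$ is dense. We work in the upper half-space model $\RR^{n-1}\times\RR_+$. Suppose that (i) holds. The map
\[
  [A_{gh}]\longmapsto\sum_{g,h}A_{gh}\otimes e_{gh}\otimes\lambda_{g^{-1}h}
\]
is isometric on $L_p$ for finite matrices with matrix entries. Hence $m_P(g^{-1}h)$ is a completely bounded Schur multiplier on the Schatten class $S_p(\ell_2\Gamma)$.

Take $Z=\ZZ^{n-1}$ and $r$ as in \eqref{eq:ball}. For $k\in Z$, choose $g_{k,l}\in\Gamma$ so that, as $l\to\infty$, the half-spaces $\{x:\langle x,g_{k,l}\nu\rangle>0\}$ converge to the Euclidean half-ball with center $(k,0)$ and radius $r$. The limit set of $\Gamma$ is the whole boundary, so we can also choose $h_{k,l}\in\Gamma$ with $h_{k,l}x_0\to(k,0)$. Then
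\[
  \lim_{l\to\infty}m_P\big(g_{k,l}^{-1}h_{k',l}\big)=\beta_r(k'-k).
\]
Schur multiplier norms do not increase under restrictions and pointwise limits. Thus the symbols $\beta_r(k'-k)$ are completely bounded on $S_p(\ell_2Z)$, uniformly in $r$. For amenable discrete groups, the completely bounded Fourier and Herz--Schur norms coincide \cite{NR}. This contradicts Fefferman's theorem, since $n-1\geq2$.

Finally, assume that (ii) fails and that $\Gamma$ is not cocompact. Choose the model so that $\infty$ is a cusp and $x_0=(0,1)$. By Bieberbach's theorem, $\Gamma$ contains the translations by a lattice $Z\subseteq\RR^{n-1}$. The half-ball centered at the origin with radius $\sqrt{r^2+1}$ contains $k\cdot x_0=(k,1)$ exactly when $|k|<r$. By density of $\Gamma\nu$, the symbol $\beta_r$ is therefore a pointwise limit of restrictions to $Z$ of left translates of $m_P|_\Gamma$. On a discrete group, none of these operations increases the norm of a multiplier on $L_p$. So $T_{m_P}$ is not even bounded on $L_p(\VN\Gamma)$.
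\end{proof}

\begin{small}
\begin{thebibliography}{99}

\bibitem{BFMS} U.~Bader, D.~Fisher, N.~Miller and M.~Stover, Arithmeticity, superrigidity, and totally geodesic submanifolds. \emph{Ann. of Math.} 193 (2021).

\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real Algebraic Geometry}. Springer, 1998.

\bibitem{Cot} M.~Cotlar, A unified theory of Hilbert transforms and ergodic theorems. \emph{Rev. Mat. Cuyana} 1 (1955).

\bibitem{Fef} C.~Fefferman, The multiplier problem for the ball. \emph{Ann. of Math.} 94 (1971).

\bibitem{GPPW} A.~M.~Gonz\'alez-P\'erez, J.~Parcet, J.~P\'erez Garc\'ia and S.~Wang, Radial Schur multipliers on trees and the failure of Fourier--Schur transference. arXiv:2610.15881.

\bibitem{GPX} A.~M.~Gonz\'alez-P\'erez, J.~Parcet and R.~Xia, Noncommutative Cotlar identities for groups acting on tree-like structures. arXiv:2209.05298.

\bibitem{Gra} L.~Grafakos, \emph{Classical Fourier Analysis}, third edition. Springer, 2014.

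\bibitem{Haa} U.~Haagerup, Group $C^\ast$-algebras without the completely bounded approximation property. \emph{J. Lie Theory} 26 (2016).

\bibitem{JMP} M.~Junge, T.~Mei and J.~Parcet, Noncommutative Riesz transforms: dimension free bounds and Fourier multipliers. \emph{J. Eur. Math. Soc.} 20 (2018).

\bibitem{LM} L.~Lifschitz and D.~W.~Morris, Bounded generation and lattices that cannot act on the line. \emph{Pure Appl. Math. Q.} 4 (2008).

\bibitem{Lon} D.~D.~Long, Immersions and embeddings of totally geodesic surfaces. \emph{Bull. London Math. Soc.} 19 (1987).

\bibitem{LX} X.-Q.~Lu and R.~Xia, Hilbert transforms on Coxeter groups and groups acting on buildings. arXiv:2508.18176.

\bibitem{Mar} G.~A.~Margulis, On the decomposition of discrete subgroups into amalgams. \emph{Selecta Math. Soviet.} 1 (1981).

\bibitem{Mei} T.~Mei, Cotlar properties, hyperbolicity, and unconditional Fourier decompositions. arXiv:2408.10949.

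\bibitem{MR} T.~Mei and \'E.~Ricard, Free Hilbert transforms. \emph{Duke Math. J.} 166 (2017).

\bibitem{Mil} J.~J.~Millson, On the first Betti number of a constant negatively curved manifold. \emph{Ann. of Math.} 104 (1976).

\bibitem{MM} A.~Mohammadi and G.~Margulis, Arithmeticity of hyperbolic 3-manifolds containing infinitely many totally geodesic surfaces. \emph{Ergodic Theory Dynam. Systems} 42 (2022).

\bibitem{NR} S.~Neuwirth and \'E.~Ricard, Transfer of Fourier multipliers into Schur multipliers and sumsets in a discrete group. \emph{Canad. J. Math.} 63 (2011).

\bibitem{PST} J.~Parcet, M.~de la Salle and E.~Tablate, The local geometry of idempotent Schur multipliers. \emph{Forum Math. Pi} 13 (2025). arXiv:2312.02895.

\bibitem{PG} J.~P\'erez Garc\'ia, A note on Hilbert transform over lattices of $\PSL_2(\CC)$. arXiv:2406.08769.

\bibitem{Pet} S.~Petermichl, Dyadic shifts and a logarithmic estimate for Hankel operators with matrix symbol. \emph{C. R. Acad. Sci. Paris} 330 (2000).

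\bibitem{PX} G.~Pisier and Q.~Xu, Non-commutative martingale inequalities. \emph{Comm. Math. Phys.} 189 (1997).

\bibitem{Rat} M.~Ratner, Raghunathan's topological conjecture and distributions of unipotent flows. \emph{Duke Math. J.} 63 (1991).

\bibitem{Sha} N.~A.~Shah, Closures of totally geodesic immersions in manifolds of constant negative curvature. In \emph{Group Theory from a Geometrical Viewpoint}, World Scientific, 1991.

\bibitem{Tro} J.~A.~Tropp, Second-order matrix concentration inequalities. \emph{Appl. Comput. Harmon. Anal.} 44 (2018).

\bibitem{WXY} S.~Wang, R.~Xia and G.~Yao, Proper cocycles, measure equivalence and $L_p$-Fourier multipliers. arXiv:2506.18320.

\end{thebibliography}
\end{small}

\end{document}
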